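\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Vol}{Vol}

\title[Nonnegative scalar curvature in a bi-Lipschitz class]{Aspherical manifolds and bi-Lipschitz obstruction to nonnegative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The solution of the aspherical conjecture excludes uniformly positive scalar curvature from the bi-Lipschitz class of the universal cover of a closed aspherical manifold. We settle the non-uniform case: if this class contains a metric of nonnegative scalar curvature, then the fundamental group is virtually abelian. The metric need not be periodic or have bounded curvature, and the dimension is arbitrary. Likewise, a Lie group diffeomorphic to $\mathbb{R}^n$ has such a metric if and only if it has a flat left invariant metric. The main tool is a Li--Yau type inequality for the {\it spinorial Fisher information}, which involves only the scalar curvature.
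\end{abstract}

\maketitle

\section{Introduction}

A guiding principle in the study of positive scalar curvature (PSC) is that it is obstructed by the large scale geometry of the universal cover. Aspherical manifolds are the basic test of this principle. After the work of Schoen--Yau \cite{SY79} and Gromov--Lawson \cite{GL83}, the nonexistence of PSC metrics on closed aspherical manifolds was proved up to dimension $5$ by Chodosh--Li \cite{CL24} and Gromov \cite{Gro20}. A recent preprint treats all dimensions.

\begin{theorem}[\cite{OAI26a}]\label{thm: closed}
Every metric of nonnegative scalar curvature on a closed aspherical manifold is flat. In particular, if there is such a metric, then the fundamental group is virtually abelian.
\end{theorem}

The homogeneous counterpart is much older. It is due to Milnor for solvable groups and to B\'erard-Bergery in general.

\begin{theorem}[\cite{Mil76,BB78}]\label{thm: homogeneous}
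On a Lie group diffeomorphic to $\mathbb{R}^n$, every left invariant metric of nonnegative scalar curvature is flat.
\end{theorem}

Both theorems concern metrics invariant under a cocompact group. To find out how much of the obstruction is due to large scale geometry, one gives up the invariance and keeps the bi-Lipschitz class.

\begin{definition}
Let $(X,g_0)$ be a complete Riemannian manifold and $\Lambda\ge1$. A smooth metric $g$ on $X$ is $\Lambda$-bi-Lipschitz to $g_0$ if
\[
\Lambda^{-2}g_0\le g\le\Lambda^2g_0 .
\]
The bi-Lipschitz class of $g_0$ consists of the metrics with this property for some $\Lambda$.
\end{definition}

A cover of a closed manifold has a canonical bi-Lipschitz class, and so does a Lie group. No bound on the derivatives of $g$ is imposed.

For {\it uniformly} positive scalar curvature the picture is complete. Gromov conjectured that no uniformly contractible manifold has it, see \cite{Gro86,Roe96}. Yu \cite{Yu98,Yu00} proved this for manifolds of bounded geometry which have finite asymptotic dimension or embed coarsely in Hilbert space. The general case follows from the width estimate of \cite{OAI26b}.

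Without uniformity the statement is false. For $n\ge2$, the graph of $\sqrt{1+|x|^2}$ over $\mathbb{R}^n$ has positive curvature and is bi-Lipschitz to the universal cover of the torus. This leaves the following problem.

\begin{problem}\label{problem}
Let $N$ be a closed aspherical manifold. If the bi-Lipschitz class of its universal cover contains a metric of positive, or nonnegative, scalar curvature, what can $\Gamma=\pi_1(N)$ be?
\end{problem}

We do not know a reference where an answer has been conjectured. The existing methods give the following.

(1) If the metric is $\Gamma$-invariant, then Theorem \ref{thm: closed} applies.

(2) If $\Gamma$ is not amenable, then the Laplacian has a spectral gap by Brooks \cite{Bro81}, and the gap can play the role of uniform positivity. This mechanism was used by Ono \cite{Ono88} and Mathai \cite{Mat92}. Together with \cite{OAI26b}, it excludes all nonamenable groups.

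(3) For metrics of bounded geometry, Roe \cite{Roe88} and Whyte \cite{Why01} obtained obstructions from the $\hat A$-class. Under this assumption one can also pass to smooth limits of translates of the metric.

The remaining case is that of an amenable group and a general metric in the class. It includes all nilmanifolds and solvmanifolds. Here there is neither a spectral gap nor a smooth limit, and the nonvanishing of the coarse index does not distinguish these spaces from $\mathbb{R}^n$. Our main result solves Problem \ref{problem}.

\begin{theorem}\label{thm1}
Let $(X,g_0)$ be the Riemannian universal cover of a closed aspherical manifold whose fundamental group is not virtually abelian. For each $\Lambda\ge1$ there is $\epsilon>0$ such that every metric $g$ which is $\Lambda$-bi-Lipschitz to $g_0$ satisfies
\[
\inf_X Sc(g)\le-\epsilon .
\]
\end{theorem}

The same phenomenon occurs for Lie groups, whether or not they have lattices.

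\begin{theorem}\label{thm2}
Let $G$ be a Lie group diffeomorphic to $\mathbb{R}^n$ which has no flat left invariant metric. Then the conclusion of Theorem \ref{thm1} holds for every left invariant metric $g_0$ on $G$.
\end{theorem}

\begin{remark}
Neither of the two bounds on $g$ can be dropped. The hyperbolic metric can be written both as $dr^2+\sinh^2r\,g_{S^{n-1}}$ and as $(1+r^2)^{-1}dr^2+r^2g_{S^{n-1}}$. So it lies above one complete flat metric and below another. Also, $\epsilon$ must depend on $\Lambda$, as rescaling shows.
\end{remark}

Behind both theorems is a restriction on volume growth, similar to the one that Bishop's inequality gives for nonnegative Ricci curvature. For $o\in X$ put
\[
V(R)=\Vol_{g_0}B_{g_0}(o,R),\qquad d(X)=\limsup_{R\to\infty}\frac{\log V(R)}{\log R}.
\]
We write $D_g$, or $D$, for the spin Dirac operator on $L^2$ spinors.

\begin{theorem}\label{thm3}
Let $(X^n,g_0)$ be a connected spin manifold on which a closed unimodular group of isometries acts cocompactly. Assume $d(X)>n$. For each $\Lambda\ge1$ there is $\epsilon>0$ with the following property: if $g$ is $\Lambda$-bi-Lipschitz to $g_0$ and $Sc(g)\ge-\epsilon$, then $D_g$ is invertible.
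\end{theorem}

We now list some consequences. The first says that the condition on the group in Theorem \ref{thm1} is optimal.

\begin{corollary}\label{cor1}
Let $\Gamma$ be the fundamental group of a closed aspherical manifold of dimension $n\ge2$. The following are equivalent.

(1) $\Gamma$ is virtually abelian.

(2) For some closed aspherical $N$ with $\pi_1(N)\cong\Gamma$, the bi-Lipschitz class of the universal cover contains a PSC metric.

(3) The same holds with nonnegative scalar curvature in place of PSC.
\end{corollary}

\begin{corollary}\label{cor2}
The bi-Lipschitz class of a simply connected nilpotent Lie group contains a metric of nonnegative scalar curvature if and only if the group is abelian.
\end{corollary}

The next one does not require asphericity.

\begin{corollary}\label{cor3}
Let $X$ be a connected normal cover of a closed $n$-manifold with deck group $\Gamma$. Suppose that $X$ is spin and that its Dirac operator has nonzero coarse index. If the bi-Lipschitz class of $X$ contains a metric of nonnegative scalar curvature, then $\Gamma$ is virtually nilpotent, with growth of degree at most $n$.
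\end{corollary}

The last one requires no group action.

\begin{corollary}\label{cor4}
Let $(X^n,g_0)$ be complete and uniformly contractible, with bounded geometry and finite asymptotic dimension. If $g$ is bi-Lipschitz to $g_0$ and $Sc(g)\ge0$, then for some $c>0$ the heat kernel of $g$ satisfies
\[
\sup_{x\in X}p_t(x,x)\ge c\,t^{-n/2}\qquad\text{for all }t\ge1 .
\]
\end{corollary}

Let us describe the idea of the proof. If $Ric\ge0$, the Fisher information $\int|\nabla u|^2/u$ of a positive solution of the heat equation with unit mass is at most $n/2t$. Hence its entropy grows no faster than $\frac n2\log t$. This goes back to Li--Yau \cite{LY86} and Bakry--\'Emery \cite{BE85}; see also \cite{Vil00,Ni04}. The Ricci tensor appears because $du$ solves the heat equation for $1$-forms.

We follow this classical computation, but replace $du$ by $D\eta$, where the spinor $\eta$ solves $\partial_t\eta=-D^2\eta$. The resulting quantity $\int|D\eta|^2/u$ obeys the same Riccati inequality as soon as $Sc\ge0$. If $0\in\spec D$, we can arrange that $\eta/u$ stays almost parallel on any prescribed time interval. The new quantity then controls the growth of a weighted entropy of $u$. Thus heat cannot everywhere spread faster than in $\mathbb{R}^n$. On the other hand, if $d(X)>n$, a Nash inequality forces it to spread faster, and this inequality is bi-Lipschitz invariant.

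The preprint \cite{OAI26b} is used only for the nonamenable case of Theorem \ref{thm1}. The amenable case, Theorems \ref{thm2} and \ref{thm3}, and Corollaries \ref{cor2}--\ref{cor4} are independent of it.

Section 2 collects the facts we need from coarse geometry. In Section 3 we set up the coupled heat flows. Section 4 contains the entropy estimate and the proof of Theorem \ref{thm3}. Theorems \ref{thm1} and \ref{thm2} are proved in Section 5, and the corollaries in Section 6.

\section{Preliminary}

All manifolds are smooth and connected. We use $\Delta=\operatorname{div}\nabla$, and $\lambda_0(g)$ denotes the bottom of the spectrum of $-\Delta_g$.

\subsection{Uniformly contractible manifolds}

A complete manifold is {\it uniformly contractible} if for each $r$ there is $r'$ such that every ball $B(x,r)$ contracts in $B(x,r')$. This property depends only on the bi-Lipschitz class. It holds for every contractible manifold with cocompact isometry group. The following filling argument is due to Gromov \cite{Gro83}.

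\begin{lemma}\label{lem: filling}
A uniformly contractible $n$-manifold $X$ has no continuous map to a simplicial complex of dimension at most $n-1$ whose fibers have uniformly bounded diameter.
\end{lemma}

\begin{proof}
Suppose the fibers have diameter at most $W$. Let $\Omega$ be a compact smooth domain containing $B(o,R)$. By compactness, the preimage of a sufficiently fine cover of the image of $\Omega$ is a cover of $\Omega$ by sets of diameter less than $W+1$. We can choose this cover finite and open, with multiplicity at most $n$. Let $p:\Omega\to P$ be a partition of unity map to its nerve, so $\dim P\le n-1$.

Send each vertex of $P$ to a point of the corresponding set. Extend over the skeleta by uniform contractibility, and approximate, to get a Lipschitz map $q:P\to X$. Then $d(qp(x),x)$ is bounded independently of $R$. Induction over the skeleta of a fine triangulation of $\Omega$ gives a homotopy from $qp$ to the inclusion whose tracks have diameter at most some $W'$ independent of $R$. For $R>W'+1$, the map $qp$ therefore has degree one over $B(o,1)$. This is impossible, since $q(P)$ has measure zero.
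\end{proof}

\begin{theorem}[\cite{OAI26b}]\label{thm: width}
Let $X$ be a complete Riemannian manifold without boundary of dimension $n\ge4$, with $-4\Delta+Sc\ge1$ as quadratic forms. Then $X$ has a continuous map to a simplicial complex of dimension at most $n-2$ whose fibers have diameter bounded in terms of $n$.
\end{theorem}

\subsection{Zero in the Dirac spectrum}

The Dirac operator of a complete spin manifold defines a class $[D]$ in the locally finite $K$-homology group $K_n(X)$. This class does not depend on the metric, and it is nonzero because it restricts to a generator on an open ball. Its image under the assembly map $K_n(X)\to K_n(C^*X)$ is the {\it coarse index}. The coarse index is the same for all metrics in a bi-Lipschitz class, and it vanishes if $D$ is invertible. For these facts see \cite{Roe96} and \cite[Chapters 10--12]{HR00}.

\begin{lemma}\label{lem: zero}
Let $(X,g_0)$ be complete and uniformly contractible, with bounded geometry. Suppose that it has finite asymptotic dimension or embeds coarsely in Hilbert space. Then $0\in\spec D_g$ for every $g$ in the bi-Lipschitz class of $g_0$.
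\end{lemma}

\begin{proof}
$X$ is contractible, hence spin. Under either hypothesis the coarse Baum--Connes conjecture holds for $(X,g_0)$, by Yu \cite{Yu98,Yu00}. For a uniformly contractible space of bounded geometry, this says that $K_n(X)\to K_n(C^*X)$ is an isomorphism \cite{HR95}. So the coarse index is nonzero.
\end{proof}

\subsection{Volume growth and the Nash inequality}

The next lemma is a form of an inequality of Coulhon and Saloff-Coste \cite{CSC93}. We recall their averaging argument in the generality we need.

\begin{lemma}\label{lem: Nash}
Suppose a closed unimodular group $G$ of isometries acts cocompactly on $(X,g_0)$. There is $C=C(g_0,G,\Lambda)$ such that, for every $g$ which is $\Lambda$-bi-Lipschitz to $g_0$,
\begin{equation}\label{eq: Nash}
\|h\|_2^2\le C\Big(R^2\|\nabla h\|_2^2+\frac{\|h\|_1^2}{V(R)}\Big)
\end{equation}
for all $R\ge1$ and $h\in W^{1,2}\cap L^1$. The norms are those of $g$.
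\end{lemma}

\begin{proof}
The three norms change by bounded factors when $g$ is replaced by $g_0$, so we assume $g=g_0$. Choose $\rho\ge1$ with $G\cdot B(o,\rho)=X$. Let $B=B(o,2\rho)$, and let $\Omega$ be a bounded connected smooth domain containing $B(o,5\rho)$. For $U=B$ or $U=\Omega$, the Haar measure of $\{\gamma:x\in\gamma U\}$ is a $G$-invariant function of $x$ which lies between two positive constants. By Fubini's theorem,
\begin{equation}\label{eq: Fubini}
C^{-1}\int_XF\le\int_G\Big(\int_{\gamma U}F\Big)d\gamma\le C\int_XF\qquad\text{for }F\ge0 .
\end{equation}

Let $\hat h(\gamma)$ be the mean of $h$ over $\gamma B$, and let $S=\{s\in G:d(o,so)\le3\rho\}$. The Poincar\'e inequality on $\gamma\Omega$ gives, for $s\in S$,
\[
|\hat h(\gamma)-\hat h(\gamma s)|^2\le C\int_{\gamma\Omega}|\nabla h|^2,\qquad
\int_{\gamma B}h^2\le C\hat h(\gamma)^2+C\int_{\gamma\Omega}|\nabla h|^2 .
\]
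Using \eqref{eq: Fubini}, we obtain
\begin{equation}\label{eq: three}
\begin{gathered}
\|\hat h-\hat h(\cdot\,s)\|_2\le C\|\nabla h\|_2,\qquad \|\hat h\|_1\le C\|h\|_1,\\
\|h\|_2\le C\|\hat h\|_2+C\|\nabla h\|_2 .
\end{gathered}
\end{equation}

Put $G_R=\{a\in G:d(o,ao)\le R+2\rho\}$. Taking $U=B$ and $F=1_{B(o,R)}$ in \eqref{eq: Fubini} shows that $V(R)\le C|G_R|$. By subdividing a geodesic from $o$ to $ao$, we write each $a\in G_R$ as a product of at most $CR$ elements of $S$. The Haar measure is right invariant, so $\|\hat h-\hat h(\cdot\,a)\|_2\le CR\|\nabla h\|_2$. The average $\bar h$ of $\hat h(\cdot\,a)$ over $a\in G_R$ therefore satisfies
\[
\|\hat h-\bar h\|_2\le CR\|\nabla h\|_2,\qquad
\|\bar h\|_2^2\le\|\bar h\|_\infty\|\bar h\|_1\le\frac{\|\hat h\|_1^2}{|G_R|}.
\]
Together with \eqref{eq: three}, this proves \eqref{eq: Nash}.
\end{proof}

We shall also use two classical facts. A finitely generated group of polynomial growth is virtually nilpotent \cite{Gro81}. A simply connected nilpotent Lie group, and each of its lattices, has polynomial growth of degree
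\begin{equation}\label{eq: Bass}
\sum_{k\ge1}k\dim(\mathfrak n_k/\mathfrak n_{k+1}),
\end{equation}
where $\mathfrak n=\mathfrak n_1\supset\mathfrak n_2\supset\cdots$ is the lower central series of its Lie algebra \cite{Bas72,Gui73}. This number exceeds $\dim\mathfrak n$ unless $\mathfrak n$ is abelian.

\section{Analytic setting for the coupled heat flows}

In this section $(X^n,g)$ is a complete spin manifold with $Sc\ge-4\kappa$ for a constant $\kappa\ge0$. No other bound on the geometry is assumed. We write $\langle\cdot,\cdot\rangle$ for the real part of the Hermitian product on spinors. By the Schr\"odinger--Lichnerowicz formula,
\[
L:=D^2+\kappa=\nabla^*\nabla+\mathcal V,\qquad \mathcal V=\tfrac14Sc+\kappa\ge0 .
\]
The operators $\Delta$, $D$ and $L$ are essentially self-adjoint on compactly supported smooth sections \cite{Che73}. By approximation, every $\zeta$ in the domain of $D$ satisfies
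\begin{equation}\label{eq: Lich}
\|\nabla\zeta\|_2^2+\int_X\mathcal V|\zeta|^2=\|D\zeta\|_2^2+\kappa\|\zeta\|_2^2 .
\end{equation}
The semigroup $P_t=e^{t\Delta}$ preserves positivity and contracts every $L^p$. Since $\mathcal V\ge0$, we have the domination
\begin{equation}\label{eq: domination}
|e^{-tL}\zeta|\le P_t|\zeta| ,
\end{equation}
see \cite{HSU80} and, for noncompact manifolds, \cite[Chapter VII]{Gun17}.

Call $(v,\zeta)$ a {\it heat pair} if
\[
v=c+P_tu_0,\qquad\zeta=e^{-tL}\zeta_0,
\]
where $c>0$ is a constant, and the function $u_0\ge0$ and the spinor $\zeta_0$ are smooth with compact support. The constant $c$ serves to make all the integrals below converge.

\begin{lemma}\label{lem: pair}
Let $(v,\zeta)$ be a heat pair. Put
\[
\varphi=\frac{\zeta}{v},\qquad w=\frac{|\zeta|^2}{v},\qquad q=2v|\nabla\varphi|^2+2\mathcal Vw .
\]
Then $\int_Xw$ and $\int_Xw\log v$ are locally Lipschitz functions of $t\in[0,\infty)$, and for almost every $t$
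\begin{align}
\frac{d}{dt}\int_Xw&=-\int_Xq,\label{eq: mass}\\
\frac{d}{dt}\int_Xw\log v&=-\int_X\Big(|\varphi|^2\frac{|\nabla v|^2}{v}+2\langle\nabla v,\nabla|\varphi|^2\rangle+q\log v\Big).\label{eq: entropy}
\end{align}
\end{lemma}

\begin{proof}
The initial data lie in the domains of all powers of $\Delta$ and $L$. By elliptic regularity, $v$ and $\zeta$ are smooth on $X\times[0,\infty)$. From $\partial_tv=\Delta v$ and $\partial_t\zeta=-L\zeta$ we get
\[
v\,\partial_t\varphi=-v\nabla^*\nabla\varphi+2\nabla_{\nabla v}\varphi-\mathcal Vv\varphi .
\]
Since $w=v|\varphi|^2$, it follows that
\begin{align*}
\partial_tw&=|\varphi|^2\Delta v-2v\langle\varphi,\nabla^*\nabla\varphi\rangle+2\langle\nabla v,\nabla|\varphi|^2\rangle-2\mathcal Vw,\\
\Delta w&=|\varphi|^2\Delta v-2v\langle\varphi,\nabla^*\nabla\varphi\rangle+2\langle\nabla v,\nabla|\varphi|^2\rangle+2v|\nabla\varphi|^2 .
\end{align*}
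Hence
\begin{equation}\label{eq: local1}
(\partial_t-\Delta)w=-q .
\end{equation}
Next, $(\partial_t-\Delta)\log v=|\nabla v|^2/v^2$ and $\nabla w=|\varphi|^2\nabla v+v\nabla|\varphi|^2$. The product rule gives
\begin{equation}\label{eq: local2}
(\partial_t-\Delta)(w\log v)=-q\log v-|\varphi|^2\frac{|\nabla v|^2}{v}-2\langle\nabla v,\nabla|\varphi|^2\rangle .
\end{equation}

It remains to justify the integration. All the following bounds are uniform in $t$. The function $v$ lies between two positive constants, and $\zeta$ is bounded by \eqref{eq: domination}. By the spectral theorem and \eqref{eq: Lich}, the sections $\nabla v$, $\zeta$, $\nabla\zeta$ and $\mathcal V^{1/2}\zeta$ are bounded in $L^2$. Hence so is $\nabla\varphi$. Therefore $w$, $w\log v$, their gradients, and the right hand sides of \eqref{eq: local1} and \eqref{eq: local2} are bounded in $L^1$.

By completeness there are compactly supported cutoff functions $0\le\chi_j\le1$ with $\chi_j\to1$ and $\|\nabla\chi_j\|_\infty\to0$. Multiply \eqref{eq: local1} and \eqref{eq: local2} by $\chi_j$ and integrate over $X\times[t_1,t_2]$. After one integration by parts, the Laplacian terms tend to zero. Dominated convergence gives the integrated forms of \eqref{eq: mass} and \eqref{eq: entropy}.
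\end{proof}

\section{Spinorial Fisher information and proof of Theorem \ref{thm3}}

We estimate the decay of heat which starts in a small region. In Subsection 4.1 we obtain a lower bound from scalar curvature. In Subsection 4.2 we obtain an upper bound from volume growth, and compare the two.

\subsection{Lower bound for the heat flow}

\begin{definition}
An $(m,K)$-partition of $(X,g)$ is a locally finite family of nonnegative functions $f_i\in C_c^\infty(X)$, at most $m$ of which are nonzero at any point, such that
\[
\sum_if_i^2=1,\qquad\sum_i|\nabla f_i|^2\le K .
\]
Given such a family, we set
\[
\Theta(T)=\sup\big\{\|P_Th\|_2^2:\ \|h\|_2=1,\ \supp h\subset\supp f_i\text{ for some }i\big\}.
\]
\end{definition}

\begin{theorem}\label{thm: heat}
Let $(X^n,g)$ be a complete spin manifold with an $(m,K)$-partition. Suppose that $0\in\spec D$ and $Sc\ge-4\kappa$, where $\kappa\ge0$. For $T>0$ put $A=\frac n2\log(1+8KT/n)$. Then
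\begin{equation}\label{eq: heat}
\log\Theta(T)\ge-2\kappa T-e^{2\kappa T}\Big(\log m+\big(\sqrt A+(\sqrt n+2)\sqrt{\kappa T}\big)^2\Big).
\end{equation}
In particular, if $Sc\ge0$, then
\begin{equation}\label{eq: heat0}
\Theta(T)\ge\frac1m\Big(1+\frac{8KT}{n}\Big)^{-n/2}.
\end{equation}
\end{theorem}

A periodic partition of $\mathbb{R}^n$ shows that the exponent in \eqref{eq: heat0} is sharp.

\begin{proof}
{\it Step 1. The flows.} Let $\psi$ be a compactly supported smooth spinor with $\|\psi\|_2=1$, and put $\tau=\|D\psi\|_2^2$. Since $0\in\spec D$, we can make $\tau$ arbitrarily small. Let $f_1,\dots,f_\ell$ be the members of the partition whose supports meet $\supp\psi$. All sums below run over $1\le i\le\ell$. The estimates will not depend on $\ell$.

Fix $b>1$ and define
\[
v_i=\frac1bP_t(f_i^2)+\frac{1-b^{-1}}{\ell},\qquad
\eta_i=e^{-tL}(f_i^2\psi),\qquad
\xi_i=D\eta_i,\qquad
\varphi_i=\frac{\eta_i}{v_i}.
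\]
Then $v_i>0$ and $\sum v_i\le1$. Since $D$ commutes with $e^{-tL}$, both $(v_i,\eta_i)$ and $(v_i,\xi_i)$ are heat pairs. We consider the mass, the spinorial Fisher information and the entropy,
\[
M=\sum\int_X\frac{|\eta_i|^2}{v_i},\qquad
J=\sum\int_X\frac{|\xi_i|^2}{v_i},\qquad
H=\sum\int_X\frac{|\eta_i|^2}{v_i}\log\frac1{v_i}\ \ge0,
\]
together with
\[
I=\sum\int_X|\varphi_i|^2\frac{|\nabla v_i|^2}{v_i},\qquad
Q=\sum\int_Xv_i|\nabla\varphi_i|^2 .
\]

At $t=0$ we have $v_i\ge f_i^2/b$ and $\xi_i=f_i(2\nabla f_i\cdot\psi+f_iD\psi)$, where the dot is Clifford multiplication. Since $\sum f_i\nabla f_i=0$ on $\supp\psi$,
\[
\sum|2\nabla f_i\cdot\psi+f_iD\psi|^2=4\sum|\nabla f_i|^2|\psi|^2+|D\psi|^2 .
\]
Moreover $s^{-1}\log(1/s)$ decreases on $(0,1]$, and $\sum f_i^2\log(1/f_i^2)\le\log m$. Consequently
\begin{equation}\label{eq: initial}
M(0)\le b,\qquad J(0)\le b(4K+\tau),\qquad H(0)\le b\log(bm).
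\end{equation}

{\it Step 2. Little mass is lost.} By \eqref{eq: mass} we have $M'\le-2Q$. In particular $M\le b$ at all times. On the other hand, $\sum\eta_i=e^{-tL}\psi$, and the Cauchy--Schwarz inequality gives
\[
\Big|\sum\eta_i\Big|^2\le\Big(\sum v_i\Big)\sum\frac{|\eta_i|^2}{v_i}\le\sum\frac{|\eta_i|^2}{v_i}.
\]
Applying Jensen's inequality to the spectral measure of $\psi$, we find
\begin{equation}\label{eq: survival}
M(T)\ge\|e^{-TL}\psi\|_2^2\ge\mu:=e^{-2(\kappa+\tau)T},\qquad\text{so}\qquad\int_0^TQ\,dt\le\frac{b-\mu}{2}.
\end{equation}

{\it Step 3. The Riccati inequality.} Apply \eqref{eq: mass} to the pairs $(v_i,\xi_i)$. With the pointwise inequality $|D\zeta|^2\le n|\nabla\zeta|^2$, this gives
\[
J'\le-2\sum\int_Xv_i\Big|\nabla\frac{\xi_i}{v_i}\Big|^2\le-\frac2n\sum\int_Xv_i\Big|D\frac{\xi_i}{v_i}\Big|^2 .
\]
As we saw in the proof of Lemma \ref{lem: pair}, $\xi_i/v_i$ and its covariant derivative lie in $L^2$. Since $X$ is complete, we may integrate by parts:
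\[
J=\sum\int_X\Big\langle\frac{\xi_i}{v_i},D\eta_i\Big\rangle
=\sum\int_X\Big\langle D\frac{\xi_i}{v_i},\eta_i\Big\rangle
\le M^{1/2}\Big(\sum\int_Xv_i\Big|D\frac{\xi_i}{v_i}\Big|^2\Big)^{1/2}.
\]
Thus $J'\le-\frac{2}{nb}J^2$. By \eqref{eq: initial} and ODE comparison,
\[
J(t)\le\frac{b(4K+\tau)}{1+2(4K+\tau)t/n}.
\]
Integrating, we get
\begin{equation}\label{eq: Fisher}
\int_0^TJ\,dt\le bA_\tau,\qquad A_\tau:=\frac n2\log\Big(1+\frac{2(4K+\tau)T}{n}\Big).
\end{equation}

{\it Step 4. Growth of the entropy.} Apply \eqref{eq: entropy} to the pairs $(v_i,\eta_i)$. Its last term has a favorable sign, because $q\ge0$ and $v_i\le1$. Therefore
\[
H'\le I+2\sum\int_X\langle\nabla v_i,\nabla|\varphi_i|^2\rangle\le I+4\sqrt{IQ}\le\big(\sqrt I+2\sqrt Q\big)^2 .
\]
From $\xi_i=D(v_i\varphi_i)=\nabla v_i\cdot\varphi_i+v_iD\varphi_i$ we obtain
\[
|\nabla v_i|\,|\varphi_i|\le|\xi_i|+\sqrt n\,v_i|\nabla\varphi_i|,
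\]
and hence $\sqrt I\le\sqrt J+\sqrt{nQ}$. It follows that $H'\le(\sqrt J+(\sqrt n+2)\sqrt Q)^2$. Minkowski's inequality on $[0,T]$, with \eqref{eq: initial}, \eqref{eq: survival} and \eqref{eq: Fisher}, now yields
\begin{equation}\label{eq: a}
H(T)\le a:=b\log(bm)+\Big(\sqrt{bA_\tau}+(\sqrt n+2)\sqrt{\tfrac{b-\mu}{2}}\Big)^2 .
\end{equation}

{\it Step 5. Return to the scalar heat flow.} At time $T$, the densities $|\eta_i|^2/(Mv_i)$ define a probability measure on $\{1,\dots,\ell\}\times X$. Jensen's inequality for the function $v_i(x)$ on this space gives
\[
-\frac{H(T)}{M(T)}\le\log\frac{\sum\|\eta_i(T)\|_2^2}{M(T)} .
\]
By \eqref{eq: survival} and \eqref{eq: a}, we conclude that $\sum\|\eta_i(T)\|_2^2\ge\mu e^{-a/\mu}$. On the other hand, \eqref{eq: domination} gives
\[
\sum\|\eta_i(T)\|_2^2\le\sum\big\|P_T(f_i^2|\psi|)\big\|_2^2\le\Theta(T)\sum\|f_i^2\psi\|_2^2\le\Theta(T).
\]
So $\log\Theta(T)\ge\log\mu-a/\mu$. The left hand side does not depend on $b$ or $\psi$. Let $b\to1$ and $\tau\to0$, and use $1-e^{-2\kappa T}\le2\kappa T$. This proves \eqref{eq: heat}.
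\end{proof}

\subsection{Upper bound from volume growth}

Suppose $(X,g_0)$ has bounded geometry. Take a maximal $1$-separated net. For each of its points $x_i$ choose a smooth function $0\le\chi_i\le1$ which equals $1$ on $B(x_i,1)$, is supported in $B(x_i,2)$, and has $|\nabla\chi_i|\le2$. Then
\begin{equation}\label{eq: partition}
f_i=\chi_i\Big(\sum_j\chi_j^2\Big)^{-1/2}
\end{equation}
is an $(m,K_0)$-partition of $(X,g_0)$ for some $m$ and $K_0$. If $g$ is $\Lambda$-bi-Lipschitz to $g_0$, the same functions form an $(m,K)$-partition of $(X,g)$ with $K=\Lambda^2K_0$. The $g$-volumes of their supports are bounded in terms of $g_0$ and $\Lambda$.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $g$ be $\Lambda$-bi-Lipschitz to $g_0$, and use the partition \eqref{eq: partition}. Suppose $h$ is supported in some $\supp f_i$ and $\|h\|_2=1$. Then
\[
\|P_th\|_1^2\le\|h\|_1^2\le\Vol_g(\supp f_i).
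\]
The function $y(t)=\|P_th\|_2^2$ has $y(0)=1$, and $y'=-2\|\nabla P_th\|_2^2$ for $t>0$. By Lemma \ref{lem: Nash} there is $C$, independent of $g$ and $h$, such that
\[
y\le-CR^2y'+\frac{C}{V(R)}\qquad\text{for all }R\ge1 .
\]
Integrating this inequality and taking the supremum over $h$, we obtain
\begin{equation}\label{eq: upper}
\Theta(T)\le\frac{C}{V(R)}+\exp\Big(-\frac{T}{CR^2}\Big).
\end{equation}

Choose $d$ with $n<d<d(X)$, and $\theta>0$ with $(2+\theta)n/2<d$. There are $R_j\to\infty$ with $V(R_j)\ge R_j^d$. For $R=R_j$ and $T=R_j^{2+\theta}$, the right hand side of \eqref{eq: upper} is $o(T^{-n/2})$. Hence we can fix one time $T$, independent of $g$, such that
\begin{equation}\label{eq: half}
\Theta(T)\le\frac1{2m}\Big(1+\frac{8KT}{n}\Big)^{-n/2}.
\end{equation}
For this $T$, the lower bound \eqref{eq: heat} is continuous in $\kappa$ and reduces to \eqref{eq: heat0} at $\kappa=0$. So there is $\kappa>0$, independent of $g$, for which \eqref{eq: heat} contradicts \eqref{eq: half}. Put $\epsilon=4\kappa$. If $Sc(g)\ge-\epsilon$, then Theorem \ref{thm: heat} shows that $0\notin\spec D_g$.
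\end{proof}

\section{The aspherical and the homogeneous case}

In this section $g$ is $\Lambda$-bi-Lipschitz to $g_0$ and $Sc(g)\ge-\epsilon$. In each case we reach a contradiction when $\epsilon$ is small in terms of $g_0$ and $\Lambda$. Comparing Rayleigh quotients, we have
\begin{equation}\label{eq: lambda}
\lambda_0(g)\ge\Lambda^{-2n-2}\lambda_0(g_0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $N^n$ be the closed aspherical manifold and $\Gamma=\pi_1(N)$.

Suppose first that $\Gamma$ is amenable. Then $\Gamma$, and hence $X$, embeds coarsely in Hilbert space \cite{Yu00}. By Lemma \ref{lem: zero}, $D_g$ is not invertible. Since $\Gamma$ is discrete, it is unimodular. So Theorem \ref{thm3} gives the contradiction, provided that $d(X)>n$.

If $d(X)\le n$, then $\Gamma$ has polynomial growth by the \v Svarc--Milnor lemma. It therefore has a nilpotent subgroup $\Gamma'$ of finite index. This is the fundamental group of a closed aspherical $n$-manifold, so it is torsion free and has cohomological dimension $n$. By Mal'cev's theorem, $\Gamma'$ is a cocompact lattice in a simply connected nilpotent Lie group, which must have dimension $n$. Formula \eqref{eq: Bass} shows that this group is abelian, contrary to the assumption on $\Gamma$. Thus $d(X)>n$.

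Now suppose that $\Gamma$ is not amenable. After replacing $N$ by $N\times\mathbb{T}^3$, and $g$ by its product with the Euclidean metric, we may assume $n\ge4$. By Brooks' theorem \cite{Bro81}, $\lambda_0(g_0)>0$. For small $\epsilon$, \eqref{eq: lambda} gives
\[
-4\Delta_g+Sc(g)\ge4\Lambda^{-2n-2}\lambda_0(g_0)-\epsilon>0 .
\]
After rescaling, Theorem \ref{thm: width} applies to $(X,g)$. Since $(X,g)$ is uniformly contractible, this contradicts Lemma \ref{lem: filling}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The manifold $(G,g_0)$ is uniformly contractible and has bounded geometry. Its asymptotic dimension is finite by \cite{CG04}. By Lemma \ref{lem: zero}, $D_g$ is not invertible.

Suppose that $G$ is not unimodular. Then some left invariant unit vector field $Z$ has constant divergence $c=-\operatorname{tr}\operatorname{ad}Z\ne0$. Integrating $\operatorname{div}(h^2Z)$ for compactly supported $h$ gives $\lambda_0(g_0)\ge c^2/4$. The Schr\"odinger--Lichnerowicz formula and Kato's inequality give $D_g^2\ge\lambda_0(g)-\epsilon/4$. By \eqref{eq: lambda}, this is positive for small $\epsilon$, a contradiction.

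Suppose that $G$ is unimodular. By Theorem \ref{thm3}, it is enough to show that $d(G)>n$. Assume the contrary. A connected Lie group has either exponential or polynomial growth, and in the latter case all eigenvalues of all $\operatorname{ad}Z$ are purely imaginary \cite{Gui73,Jen73}. So the Levi factor of $G$ is compact. Since $G$ is contractible, this factor is trivial and $G$ is solvable.

A simply connected solvable Lie group of polynomial growth carries a second, nilpotent, Lie group structure, called its nilshadow, and a metric which is left invariant for both structures \cite[Section 3]{Bre14}. The nilshadow has dimension $n$ and growth of degree at most $n$. By \eqref{eq: Bass} it is abelian, so this metric is flat. This contradicts the assumption on $G$.
\end{proof}

\section{Proof of the Corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
Clearly (2) implies (3), and (3) implies (1) by Theorem \ref{thm1}. Assume (1). Then $\Gamma$ is finitely generated, torsion free and virtually $\mathbb{Z}^n$. So it is the fundamental group of a closed flat $n$-manifold \cite{AK57}. On the universal cover $\mathbb{R}^n$, take $g=g_{Euc}+dF^2$ with $F=\sqrt{1+|x|^2}$. Then $g_{Euc}\le g\le2g_{Euc}$. The Hessian of $F$ is positive definite, so $g$ has positive sectional curvature by the Gauss equation.
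\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The group is diffeomorphic to $\mathbb{R}^n$. If it is abelian, it has a flat left invariant metric. Otherwise its growth has degree greater than $n$ by \eqref{eq: Bass}. Then it has no flat left invariant metric, and Theorem \ref{thm2} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Since the coarse index is nonzero, $D_g$ is not invertible for any $g$ in the bi-Lipschitz class. Theorem \ref{thm3} gives $d(X)\le n$. The conclusion follows from the \v Svarc--Milnor lemma and \cite{Gro81}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
By Lemma \ref{lem: zero}, $0\in\spec D_g$. So \eqref{eq: heat0} holds for the partition \eqref{eq: partition}. The operator norm of $P_T$ on functions supported in $\supp f_i$ is at most its Hilbert--Schmidt norm. Hence
\[
\Theta(T)\le\sup_i\int_{\supp f_i}p_{2T}(x,x)\,d\!\Vol_g(x)\le C\sup_{x\in X}p_{2T}(x,x).
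\]
Taking $T=t/2$ completes the proof.
\end{proof}

\end{document}
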